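# Multilinear maximal operators along homogeneous curves below the exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $n$-linear maximal operator along a homogeneous polynomial curve is known to be bounded into $L^p$ for $p>1/2$. For $n\ge3$ we prove bounds into $L^p$ for every $p>10/21$, in an explicit range of input exponents. The only exceptions are one curve and its dilates, for which no bound with $p<1/2$ is possible. The proof uses the two-ends Furstenberg inequality.

## 1. Introduction

Let $\gamma_i(t)=a_it^{d_i}$, $1\le i\le n$, where $a_i\neq0$ and the $d_i$ are distinct positive integers. Put
$$M_\gamma(f_1,\dots,f_n)(x)=\sup_{r>0}\frac1r\int_0^r\prod_{i=1}^n|f_i(x-\gamma_i(t))|\,dt .$$
We study the inequality
$$\|M_\gamma(f_1,\dots,f_n)\|_{p}\lesssim\prod_{i=1}^n\|f_i\|_{p_i},\qquad 1<p_i\le\infty,\quad \frac1p=\sum_i\frac1{p_i}.\tag{1}$$

### Previous results

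- Becker and Krause [BK] proved (1) for $p\ge1$.
- Hu and Lie [HL] proved (1) for $p>1/2$, by interpolation from the bilinear case, and conjectured the range $p>1/n$. They identified a single-scale estimate as the obstruction to any bound below $1/2$, and suggested that incidence geometry would be needed.
- Guo, Li and Zhan [GLZ] obtained the range $p>1/2$ uniformly in the coefficients, and also for the $n$-linear Hilbert transform. They showed that (1) fails for all $p<1/2$ on the curve $(t^{d_i}/d_i)_i$. For the Hilbert transform along $(t^{d_i})_i$, with some $d_i$ odd, they showed that each $p\in(1/n,1/2)$ fails for some choice of the $p_i$.

To my knowledge, no case of (1) with $p<1/2$ was known for any homogeneous curve.

### New results

Call a triple of distinct indices $\{i,j,l\}$ *good* if there is no $t>0$ with $\gamma_i'(t)=\gamma_j'(t)=\gamma_l'(t)$. All triples are good for the curves $(t^{d_1},\dots,t^{d_n})$, because $d\mapsto\log(dt^{d-1})$ is strictly concave.

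Let $\mathcal P_\gamma\subset[0,1]^n$ be the convex hull of the points
$$0,\qquad e_i,\qquad e_i+e_j\ \ (i\ne j),\qquad \tfrac7{10}(e_i+e_j+e_l)\ \ (\{i,j,l\}\text{ good}).$$
Write $\theta=(1/p_1,\dots,1/p_n)$. The first three kinds of points give the known range $p>1/2$.

**Theorem 1.** *Inequality (1) holds whenever $\theta$ is in the interior of $\mathcal P_\gamma$. In particular, if all triples are good, it holds whenever*
$$\frac1p<2+\min\Big\{\frac1{10},\ \frac13\min_i\Big(1-\frac1{p_i}\Big)\Big\}.\tag{2}$$

**Corollary 2.** *Let $n\ge3$. Then (1) holds for some exponents with $p<1/2$ if and only if there is no $t_0>0$ with $\gamma_1'(t_0)=\dots=\gamma_n'(t_0)$. In that case every $p>10/21$ occurs.*

Thus $(t^{d_i}/d_i)_i$ and its dilates are the only curves for which $1/2$ cannot be crossed.

The failure of the range $p>1/n$ is due to [GLZ]. For comparison with (2), we include a quantitative necessary condition valid for all coefficients.

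**Proposition 3.** *If (1) holds, then $3/p_i+1/p_j+1/p_l\le4$ for all distinct $i,j,l$.*

For example, let $\gamma=(t,t^2,t^3)$ and $\mu=\min_i(1-1/p_i)$. Then (1) is true if $1/p-2<\mu/3$ and false if $1/p-2>2\mu$. In particular $M_\gamma$ maps $L^q\times L^q\times L^q$ to $L^{q/3}$ for $q>10/7$. The previous range was $q>3/2$, and the bound fails for $q<5/4$. I do not determine the sharp constant between $1/3$ and $2$.

### Method and conventions

A large level set of a trilinear average forces a product of two input sets to satisfy a non-concentration condition. Cauchy–Schwarz then gives a point–curve incidence problem, as in work on the Elekes–Szabó problem [ES, RZ].

The rectangular non-concentration condition (3) below, and its combination with the two-ends inequality, come from Demeter and O'Regan [DO]; see [OWY, LPPS] for related work with curves. The passage from one scale to the maximal operator is a bootstrap in the style of Nagel, Stein and Wainger [NSW].

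All sets are Borel and have finite measure. For $A\subset\mathbb R$ let
$$m_A(r)=\sup\{|A\cap J|:\ J\text{ an interval of length }r\}.$$

## 2. Two quoted theorems

Let $\Delta_j$ be smooth Littlewood–Paley projections to frequencies of size $2^j$, with $\sum_j\Delta_j=I$. Put
$$\mathcal B_k(f_1,\dots,f_n)(x)=\int_0^1\prod_if_i(x-\gamma_i(2^{-k}t))\,dt.$$

**Theorem A** ([BK, Proposition 2.1], based on [KMPWW, Theorem 6.1]). *There is $c>0$ such that, for $k\in\mathbb Z$ and integers $s_i\ge0$,*
$$\|\mathcal B_k(\Delta_{kd_1+s_1}f_1,\dots,\Delta_{kd_n+s_n}f_n)\|_1\lesssim2^{-c\max s_i}\prod_i\|f_i\|_n.$$

The next result is the case $t=1$ of the main theorem of O'Regan, Wu and Yi [OWY]. For lines it is due to Wang and Wu [WW].

**Theorem B.** *Let $C_0\ge1$ and $0<\varepsilon<1$, and let $\delta\le1$ be dyadic. Let $\mathcal F$ be a finite subset of the ball of radius $C_0$ in $C^2[-2,2]$. Assume:*

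1. *If $h$ is a difference of two elements of $\mathcal F$, then $\|h\|_{C^2}\le C_0\inf_x(|h(x)|+|h'(x)|)$.*
2. *Each $C^2$-ball of radius $s\ge\delta$ contains at most $C_0s/\delta$ elements of $\mathcal F$.*
3. *For each $f\in\mathcal F$, $Y(f)$ is a set of at least $N$ dyadic $\delta$-squares that lie over $[0,1]$ and meet the graph of $f$. Each disc of radius $\delta^\varepsilon$ meets at most $C_0\delta^{\varepsilon^2}\#Y(f)$ of them.*

*Then*
$$\#\bigcup_{f\in\mathcal F}Y(f)\gtrsim_{C_0,\varepsilon}\delta^{1/2+\varepsilon}N^{3/2}\,\#\mathcal F.$$

In [OWY] the family is $\delta$-separated and lies in the unit ball. One reduces to that case by compressing the vertical axis by a fixed power of two and passing to a subfamily of comparable size. Their factor $\gamma_{\mathcal P,1}$ is $O(1)$, since the squares meet a Lipschitz graph.

## 3. Incidence estimates for measurable sets

**Lemma 4.** *There is an absolute constant $\iota>0$ with the following property. Let $g(x,\ell)$, $\ell=(\xi,\zeta)$, be smooth on $[-4,4]^3$, with $\|g-(\zeta+x\xi)\|_{C^3}\le\iota$. Suppose $L\subset[-1,1]^2$ satisfies*
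$$|\{\ell\in L:\ |\xi-\xi_0|\le s,\ |g(x_0,\ell)-y_0|\le rs\}|\le Ksr^{1/2}\tag{3}$$
*for all $|x_0|\le1$, $\xi_0,y_0\in\mathbb R$ and $r,s\in(0,1]$. Then for $P\subset\mathbb R^2$ and small $\varepsilon>0$,*
$$\int_L\int_{-1/2}^{1/2}1_P(x,g(x,\ell))\,dx\,d\ell\lesssim K^{2/3-\varepsilon}(|L|+|P|).$$
*The constant depends only on $\varepsilon$ and on bounds for finitely many derivatives of $g$.*

*Proof.* We may assume that $K\le1$ and that $P$ is bounded. Let $0\le\chi\le1$ be smooth, supported in $(-1,1)$, and equal to $1$ on $[-\frac12,\frac12]$. Put
$$Rf(\ell)=\int f(x,g(x,\ell))\chi(x)\,dx.$$
We first show that if $E$ is a finite union of dyadic $\delta$-squares, then
$$\mu^{3/2}|\{\ell\in L:R1_E(\ell)>\mu\}|\lesssim\delta^{-4\varepsilon}K|E|.\tag{4}$$

*Two-ends reduction.* Let $\ell$ belong to this level set. For a dyadic interval $J\subset[-1,1]$ with $\delta\le|J|\le1$, let $Y_J(\ell)$ be the set of squares of $E$ over $J$ that meet the graph of $g(\cdot,\ell)$. Choose $J=[x_0,x_0+r)$ to maximize $|J|^{-\varepsilon}\#Y_J(\ell)$. Then
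$$\#Y_J(\ell)\ge N:=\tfrac12\mu\delta^{\varepsilon-1}.$$
By maximality, after dilation by $1/r$ these squares satisfy condition 3 of Theorem B at scale $\delta'=\delta/r$.

Choose $y_0\in r\mathbb Z$ with $g(x_0,\ell)\in[y_0,y_0+r)$. Let $L'$ be the set of $\ell$ giving a particular pair $(J,y_0)$. For $\ell\in L'$ put
$$f_\ell(x)=\frac{g(x_0+rx,\ell)-y_0}{r},\qquad \pi(\ell)=(\xi,f_\ell(0)).$$
The $f_\ell$ are bounded in $C^2[-2,2]$. For $h=f_\ell-f_{\ell'}$ and every $|x|\le2$,
$$h'(x)=\xi-\xi'+O(\iota|\ell-\ell'|),\qquad |h''(x)|\lesssim|\ell-\ell'|\lesssim|\xi-\xi'|+|h(x)|.$$
For small $\iota$ it follows that
$$|h(x)|+|h'(x)|\sim\|h\|_{C^2}\sim|\pi(\ell)-\pi(\ell')|.$$
This gives condition 1.

*Selecting curves.* Take a maximal set $\mathcal L\subset L'$ such that each dyadic square of side $s\in[\delta',1]$ contains at most $s/\delta'$ points of $\pi(\mathcal L)$. This gives condition 2. By maximality, $\pi(L')$ is covered by squares for which equality holds. Summing (3) over the maximal such squares gives
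$$|L'|\le Kr^{1/2}\delta'\,\#\mathcal L.$$
By Theorem B, the number of squares of $E$ within $O(r)$ of $(x_0,y_0)$ is
$$\gtrsim(\delta')^{1/2+\varepsilon}N^{3/2}\frac{|L'|}{Kr^{1/2}\delta'}\gtrsim\delta^{3\varepsilon-2}\mu^{3/2}\frac{|L'|}{K}.$$
For fixed $r$ these neighbourhoods have bounded overlap. Summing over them and over the $O(\log(2/\delta))$ values of $r$ proves (4).

*Removing the discretization.* Integrating (4) in $\mu$ gives
$$\int_LR1_E\lesssim(\delta^{-4\varepsilon}K|E|)^{2/3}|L|^{1/3}.$$
Let $f$ be a standard nonnegative mollification of $1_P$ at scale $\delta$. Let $f^*$ equal the supremum of $f$ on each dyadic $\delta$-square. Then $0\le f^*\le1$ and $\int f^*\lesssim|P|$. Applying the last bound to the level sets of $f^*$, and using Jensen's inequality, gives
$$\int_LRf\lesssim(\delta^{-4\varepsilon}K|P|)^{2/3}|L|^{1/3}.$$

Since $|\det\partial(g,g_x)/\partial(\xi,\zeta)|\sim1$, the Radon transform $R$ has nonvanishing rotational curvature. It therefore maps $H^{-1/2}(\mathbb R^2)$ to $L^2([-1,1]^2)$; see [S, Chapter XI, §3]. Hence
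$$\int_L|R(1_P-f)|\lesssim\delta^{1/2}|P|^{1/2}|L|^{1/2}.$$
Take $\delta\sim K^2$ and rename $\varepsilon$. ∎

Call a function *tame* if it is smooth on a neighbourhood of the origin of fixed size, and each of its derivatives is $O(1)$. The next lemma allows small curvature.

**Lemma 5.** *Let $\Gamma(x,\xi,\eta)$ be tame, with $\Gamma(0)=0$ and $|\Gamma_\xi|\sim|\Gamma_\eta|\sim1$. Suppose that*
$$\partial_x\log|\Gamma_\xi/\Gamma_\eta|=\tau\Omega,$$
*where $0<\tau\le1$, $\Omega$ is tame and $|\Omega|\sim1$. There is $\varsigma>0$, depending only on these implicit bounds, with the following property. If $m_A(r)m_B(r)\le Dr$ for $0<r\le1$, then for all $P\subset\mathbb R^2$,*
$$\int_{[-\varsigma,\varsigma]^3}1_A(\xi)1_B(\eta)1_P(x,\Gamma(x,\xi,\eta))\lesssim_\varepsilon(D\tau^{-1/2})^{2/3-\varepsilon}(|A||B|+|P|).$$

*Proof.* Replace $\eta$ by the coordinate $\zeta=\Gamma(0,\xi,\eta)$, and write $\Gamma=\widetilde\Gamma(x,\xi,\zeta)$. With $q=\Gamma_\xi/\Gamma_\eta$,
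$$\widetilde\Gamma_\xi=\Gamma_\eta\,\big(q(x,\xi,\eta)-q(0,\xi,\eta)\big)=\tau x\,\Gamma_\eta\int_0^1(q\Omega)(sx,\xi,\eta)\,ds.$$
Define $Z(x,y)$ near the origin by $Z(x,\widetilde\Gamma(x,0,\zeta))=\zeta$. It is tame, and $|Z_y|\sim1$. Integrating in $\xi$ gives
$$Z(x,\widetilde\Gamma(x,\xi,\zeta))=\zeta+\tau x\xi\,\Theta(x,\xi,\zeta),$$
where $\Theta$ is tame and $|\Theta|\sim1$.

Put $h=4\varsigma^2\tau\Theta(0)$. For $\zeta_0\in h\mathbb Z$ with $|\zeta_0|\lesssim\varsigma$, substitute
$$x=2\varsigma x',\qquad\xi=2\varsigma\xi',\qquad\zeta=\zeta_0+h\zeta',\qquad Z=\zeta_0+hz'.$$
The curves become $z'=\zeta'+x'\xi'\,\Theta/\Theta(0)$. This function has bounded derivatives and is $O(\varsigma)$-close to $\zeta'+x'\xi'$ in $C^3$. Fix $\varsigma$ small enough for Lemma 4.

Let $L$ be the image of the part of $(A\times B)\cap[-\varsigma,\varsigma]^2$ where $|\zeta'|\le1$. Consider the preimage of a set as in (3). On it, $\xi$ varies by $O(s)$, and $\Gamma$ at one fixed value of $x$ varies by $O(\tau rs)$. So it has diameter $O(s)$, and its horizontal and vertical slices have diameter $O(\tau rs)$. Its measure is therefore
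$$\lesssim\min\{m_A(s)m_B(\tau rs),\ m_B(s)m_A(\tau rs)\}\le Ds(\tau r)^{1/2},$$
where we bounded the minimum by the geometric mean.

The substitution multiplies areas by $\sim1/\tau$, both for the parameters and for the points. So (3) holds with $K\sim D\tau^{-1/2}$. Only the part of $P$ with $|z'|\le3$ matters. Apply Lemma 4 and sum over $\zeta_0$, using bounded overlap of the strips. ∎

## 4. The trilinear estimate

Let $\phi_1,\phi_2,\phi_3$ be smooth on $[-\frac12,\frac32]$. Put
$$u=\phi_3-\phi_1,\qquad v=\phi_3-\phi_2,\qquad w=v-u,$$
$$\omega=\frac{u'v''-u''v'}{u'v'w'}=-\frac1{u'}\Big(\log\Big|\frac{v'}{w'}\Big|\Big)'=\frac1{v'}\Big(\log\Big|\frac{w'}{u'}\Big|\Big)'.\tag{5}$$
Let $0<\alpha,\tau\le1$ and $1\le\kappa\le1/\alpha$. We say that $\phi$ has *type* $(\alpha,\kappa,\tau)$ if
$$|u'|\sim|v'|\sim1,\qquad|w'|\sim\alpha,\qquad|\omega'|\sim\tau,\qquad|\phi_1'|\lesssim\kappa\alpha,$$
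and each derivative of positive order of $u$, $v$, $w/\alpha$ and $\omega/\tau$ is $O(1)$. Constants below depend on these implicit bounds, but not on $\alpha,\kappa,\tau$.

**Proposition 6.** *Let $\phi$ have type $(\alpha,\kappa,\tau)$, and let $0<\lambda\le1$. Suppose that*
$$\int_0^11_A(x-\phi_1(t))\,1_B(x-\phi_2(t))\,1_C(x-\phi_3(t))\,dt\ge\lambda\qquad\text{for all }x\in F.$$
*Then*
$$\lambda^{10+\varepsilon}|F|^{21}\lesssim_\varepsilon\kappa^9\tau^{-1}(|A||B||C|)^7.$$

*Proof.* Translating the sets, assume $\phi_i(0)=0$. The part of $F$ in a unit interval involves only the parts of $A,B,C$ within distance $O(1)$ of it. By Hölder's inequality we may therefore assume that $F$ lies in a unit interval, and that $|F|>0$.

Use the coordinates
$$c=x-\phi_3(t),\qquad a=x-\phi_1(t)=c+u(t),\qquad b=x-\phi_2(t)=c+v(t)=a+w(t).$$
Choose $G\subset F\times[0,1]$ on which $(a,b,c)\in A\times B\times C$, and whose slice over each $x\in F$ has measure exactly $\lambda$. Then
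$$|G|=\lambda|F|\le\min\{1,|A|,|B|\},\qquad|G|\lesssim|A||C|,\qquad|G|\lesssim|B||C|.\tag{6}$$
The last two bounds follow by changing variables to $(a,c)$ and to $(b,c)$.

We write $\lessapprox$ for inequality up to a factor $O_\varepsilon(|G|^{-O(\varepsilon)})$. Put
$$D=(\kappa/|F|)^2|A||B|,\qquad\text{so that}\quad D\ge|A||B|\ge|G|^2.$$

**Step 1: non-concentration.** We find $A_*\subset A$ and $B_*\subset B$ such that $G_*=G\cap\{a\in A_*,\,b\in B_*\}$ satisfies $|G|\lessapprox|G_*|$, and
$$m(r):=m_{A_*}(r)m_{B_*}(r)\lessapprox Dr\max(r,\alpha)\qquad(r>0).\tag{7}$$

Let $U,V$ be intervals of length $r\le\alpha$. The conditions $a\in U$, $b\in V$ confine $t$ to an interval of length $O(r/\alpha)$. They therefore confine $x=a+\phi_1(t)$ to an interval of length $O(\kappa r)$. Similarly, if $|W|=\alpha$, then $a\in W$ confines $x$ to an interval of length $O(\kappa\alpha)$. Thus
$$|G\cap\{a\in U,\,b\in V\}|\lesssim\kappa\lambda r,\qquad|G\cap\{a\in W\}|\lesssim\kappa\lambda\alpha.\tag{8}$$

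For $0\le j\le\lceil2/\varepsilon\rceil$, partition $\mathbb R$ into intervals of length $r_j=\alpha|G|^{j\varepsilon}$. Classify each point of $A$ by the dyadic sizes of the densities of $A$ in the intervals containing it. All densities below $|G|^2$ count as one size. Do the same for $B$. There are $\lessapprox1$ pairs of classes, so some pair $A_*,B_*$ has $|G|\lessapprox|G_*|$.

Fix $r=r_j$. If either selected density is below $|G|^2$, then $m(r)\lesssim|G|^2r^2\le D\alpha r$. Otherwise
$$m(r)\lesssim\frac{|A||B|}{N_AN_B},$$
where $N_A$ and $N_B$ count the partition intervals meeting $A_*$ and $B_*$.

Partition $\mathbb R$ into intervals $W$ of length $\alpha$. Let $N_A(W)$ and $N_B(W)$ count those of the above intervals that are within $O(\alpha)$ of $W$. Since $|b-a|\lesssim\alpha$, (8) gives
$$|G_*|\lesssim\kappa\lambda\sum_W\min\{\alpha,\,rN_A(W)N_B(W)\}\lesssim\kappa\lambda(\alpha rN_AN_B)^{1/2}.$$
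The last step uses the geometric mean and Cauchy–Schwarz. Hence $m(r_j)\lessapprox D\alpha r_j$.

By monotonicity, (7) follows for $\alpha|G|^2\le r\le\alpha$. For smaller $r$ use $m(r)\le r^2$. For $r>\alpha$ use $m(r)\lesssim(r/\alpha)^2m(\alpha)$. This proves (7). Since $m(r)\le D$, we also have $m(r)\lessapprox Dr$ for all $r$.

**Step 2: Cauchy–Schwarz.** View $G_*$ in the measure-preserving coordinates $(c,t)$. Let $Q$ be the measure of the set of $(c,t,\tilde t)$ with $(c,t),(c,\tilde t)\in G_*$. Then
$$|G|^2\lessapprox|C|\,Q.\tag{9}$$
Write $\tilde a=c+u(\tilde t)$ and $\tilde b=c+v(\tilde t)$. Since $\tilde a\in A_*$ and $\tilde b\in B_*$, the region $|t-\tilde t|\le\sigma_0$ contributes to $Q$ at most
$$O\big(|G|\min\{m_{A_*}(\sigma_0),m_{B_*}(\sigma_0)\}\big)\lessapprox|G|(D\sigma_0)^{1/2}.\tag{10}$$
For $\sigma\le1$, let $Q_\sigma$ be the contribution of the region $\sigma\le|t-\tilde t|\le2\sigma$. In the next two steps we prove
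$$Q_\sigma\lessapprox(\sigma\tau)^{-1/3}D^{7/6}(|A||B|)^{1/2}.\tag{11}$$

**Step 3: one box.** The map $(c,t,\tilde t)\mapsto(a,\tilde b,c)$ is injective, with Jacobian of size $\sim1$. Tile its target by boxes whose sides are a small fixed multiple of $\alpha\sigma$, $\alpha\sigma$, $\sigma$. In each box that meets the region, choose a base point in the region, denoted by the subscript $0$. Rescale:
$$a=a_0+\alpha\sigma\xi,\quad\tilde b=\tilde b_0+\alpha\sigma\eta,\quad c=c_0+\sigma s,\quad b=b_0+\alpha\sigma X,\quad\tilde a=\tilde a_0+\alpha\sigma Y.$$
Then
$$u(t)-u(t_0)=\sigma(\alpha\xi-s),\qquad v(\tilde t)-v(\tilde t_0)=\sigma(\alpha\eta-s).$$
So $(t-t_0)/\sigma$ and $(\tilde t-\tilde t_0)/\sigma$ are tame. Hence so are
$$X(\xi,s)=\xi+\frac{w(t)-w(t_0)}{\alpha\sigma},\qquad Y(\eta,s)=\eta-\frac{w(\tilde t)-w(\tilde t_0)}{\alpha\sigma}.$$
Their first derivatives
$$X_\xi=\frac{v'}{u'}(t),\quad X_s=-\frac{w'}{\alpha u'}(t),\quad Y_\eta=\frac{u'}{v'}(\tilde t),\quad Y_s=\frac{w'}{\alpha v'}(\tilde t)$$
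all have size $\sim1$. Eliminating $s$ gives a tame function $Y=\Gamma(X,\xi,\eta)$, with $|\Gamma_\xi|\sim|\Gamma_\eta|\sim1$ and
$$\frac{\Gamma_\xi}{\Gamma_\eta}=-\frac{Y_sX_\xi}{Y_\eta X_s}=\frac{v'}{w'}(t)\,\frac{w'}{u'}(\tilde t).$$
We have $\partial_st=-\sigma/u'(t)$ and $\partial_s\tilde t=-\sigma/v'(\tilde t)$. So (5) gives
$$\partial_X\log\Big|\frac{\Gamma_\xi}{\Gamma_\eta}\Big|=\tau\sigma^2\,\Omega,\qquad\Omega=\frac{\omega(t)-\omega(\tilde t)}{\tau\sigma X_s}.$$
On a small fixed neighbourhood of the origin, $|t-\tilde t|\sim\sigma$. There $\Omega$ is tame and $|\Omega|\sim1$.

We apply Lemma 5, with $\tau\sigma^2$ in place of $\tau$, to the rescaled local parts of $A_*$ and $B_*$. For $P$ we take the rescaled local part of $B_*\times A_*$. By (7),
$$(\alpha\sigma)^{-2}m(\alpha\sigma r)\lessapprox(D/\sigma)\,r\qquad(0<r\le1).$$
The $\varepsilon$-loss in Lemma 5 is $\lessapprox1$, because $D\ge|G|^2$. So the box contributes
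$$\lessapprox\sigma\,(D\sigma^{-2}\tau^{-1/2})^{2/3}\,|(A_*\times B_*)\cap S|=(\sigma\tau)^{-1/3}D^{2/3}\,|(A_*\times B_*)\cap S|.\tag{12}$$
Here $S$ is the union of two squares of side $O(\alpha\sigma)$, centred at $(a_0,\tilde b_0)$ and $(\tilde a_0,b_0)$.

**Step 4: summing the boxes.** Let $h=\max(\alpha,\sigma)$. Fix a point $(y,z)$. If it lies in the set $S$ of some box, then
$$z-y=w(t_0)+O(\sigma),\qquad c_0=y-u(t_0)+O(\sigma).$$
The first relation gives $|z-y|\lesssim h$, and confines $t_0\in[0,1]$ to an interval of length $O(\sigma/h)$. The second then leaves $O(1/h)$ choices for the $c$-side of the box.

Given that side, $t_0$ and $\tilde t_0$ are determined up to $O(\sigma)$. So $b_0-a_0=w(t_0)$ and $\tilde b_0-\tilde a_0=w(\tilde t_0)$ are determined up to $O(\alpha\sigma)$, and hence so is $(a_0,\tilde b_0)$. Thus $(y,z)$ lies in $S$ for $O(1/h)$ boxes. By (7),
$$\sum_{\rm boxes}|(A_*\times B_*)\cap S|\lesssim\frac{\min\{|A|m_{B_*}(h),\,|B|m_{A_*}(h)\}}h\le\frac{(|A||B|m(h))^{1/2}}h\lessapprox(D|A||B|)^{1/2}.$$
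Together with (12), this proves (11).

**Step 5: conclusion.** Sum (11) over dyadic $\sigma\ge\sigma_0/2$ and add (10). For every $\sigma_0>0$,
$$Q\lessapprox|G|D^{1/2}\sigma_0^{1/2}+\tau^{-1/3}D^{7/6}(|A||B|)^{1/2}\sigma_0^{-1/3}.$$
Choosing $\sigma_0$ to make the two terms equal gives
$$Q^5\lessapprox\tau^{-1}|G|^2D^{9/2}(|A||B|)^{3/2}=\tau^{-1}|G|^2(\kappa/|F|)^9(|A||B|)^6.$$
By (9),
$$\lambda^8|F|^{17}\lessapprox\kappa^9\tau^{-1}(|A||B|)^6|C|^5.$$
Multiplying by $\lambda^2|F|^2\lesssim|A||B||C|^2$, which follows from (6), gives
$$\lambda^{10}|F|^{19}\lessapprox\kappa^9\tau^{-1}(|A||B||C|)^7.$$
The hidden factor is $(\lambda|F|)^{-O(\varepsilon)}$ and $|F|\le1$, so the proposition follows. ∎

## 5. A uniform single-scale estimate

**Proposition 7.** *If $\theta$ is in the interior of $\mathcal P_\gamma$, then $\|\mathcal B_k(f_1,\dots,f_n)\|_p\lesssim\prod_i\|f_i\|_{p_i}$, uniformly in $k\in\mathbb Z$.*

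*Proof.* Define $\mathcal A_k$ like $\mathcal B_k$, but integrating over $[1,2]$. Since $\mathcal B_k=\sum_{j\ge1}2^{-j}\mathcal A_{k+j}$, it suffices to treat $\mathcal A_k$.

We claim that for the trilinear average belonging to a good triple, and $0<\lambda\le1$,
$$\lambda^{10+\varepsilon}\,|\{\mathcal A_k(1_A,1_B,1_C)>\lambda\}|^{21}\lesssim_\varepsilon(|A||B||C|)^7.\tag{13}$$
This is a restricted weak-type bound at the point $\frac7{10+\varepsilon}(e_i+e_j+e_l)$. By [HL], bounds also hold at points arbitrarily close to each of the other generators of $\mathcal P_\gamma$. The multilinear Marcinkiewicz theorem [G, §7.2] then gives the proposition.

Inequality (13) is invariant under relabelling the three functions and under dilating $x$. We prove it in two regimes.

*Large $|k|$.* After relabelling and dilating, the three functions are $\beta_it^{d_i}$, where $|\beta_3|=1$, and $\beta_2$ and $\beta_1/\beta_2$ are as small as we wish. On $[\frac12,\frac52]$, the functions $u$, $v$, $w/\beta_2$ and $\omega$ are then close, with their derivatives, to
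$$\beta_3t^{d_3},\qquad\beta_3t^{d_3},\qquad-t^{d_2},\qquad\frac{d_2-d_3}{\beta_3d_3t^{d_3}}.$$
After translating $t$, the triple has type $(|\beta_2|,1,1)$ with uniform constants. Proposition 6 gives (13).

*The finitely many remaining $k$.* Absorb $2^{-k}$ into the coefficients, and form $u,v,w,\omega$ from the three $\gamma_i$. By compactness it suffices to integrate over a small neighbourhood of each $t_0\in[1,2]$.

Split this neighbourhood into intervals $I_\rho=t_0\pm[\rho,2\rho]$, with $\rho$ small and dyadic, and put
$$\phi_i(t)=\rho^{-1}\gamma_i(t_0\pm\rho(1+t)).$$
The function (5) belonging to $\phi$ is $\rho\,\omega(t_0\pm\rho(1+t))$. There are two cases.

(a) *The three derivatives at $t_0$ are distinct.* Label the indices by increasing degree. The large-scale computation shows that the rational function $\omega$ is not constant. So
$$u'v''-u''v'-\omega(t_0)u'v'w'$$
is a nonzero polynomial. It has at most nine monomials: three from the Wronskians $\gamma_i'\gamma_j''-\gamma_i''\gamma_j'$, and six from the Vandermonde product $u'v'w'$. By Descartes' rule of signs, $\omega-\omega(t_0)$ vanishes at $t_0$ to some order $1\le\nu\le8$. Thus $\phi$ has type $(1,1,\rho^{\nu+1})$.

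(b) *Two derivatives coincide at $t_0$.* Relabel so that $w'(t_0)=0$. Since the triple is good, $u'(t_0)v'(t_0)\ne0$. The binomial $w'$ has a simple zero at $t_0$, so $\omega$ has a simple pole there by (5). Thus $\phi$ has type $(\rho,1/\rho,1)$.

In both cases $\kappa^9\tau^{-1}\le\rho^{-9}$. Fix a small $c>0$, and let $F_\rho$ be the set where the integral over $I_\rho$ exceeds $c\lambda\rho^{1/20}$. These sets cover the level set in question.

Apply Proposition 6 at level $c\lambda\rho^{-19/20}$; if this level exceeds $1$, then $F_\rho$ is empty. We obtain
$$\lambda^{10+\varepsilon}|F_\rho|^{21}\lesssim\rho^{1/2}(|A||B||C|)^7.$$
Summing $|F_\rho|$ over $\rho$ proves (13). ∎

## 6. Proof of Theorem 1

We use induction on $n$; the case $n\le2$ is known [HL]. Fix $\theta$ in the interior of $\mathcal P_\gamma$. Let $C_N$ be the best constant in
$$\Big\|\max_{|k|\le N}\mathcal B_k(|f_1|,\dots,|f_n|)\Big\|_p\le C_N\prod_i\|f_i\|_{p_i}.$$
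It is finite by Proposition 7. It suffices to bound $C_N$ uniformly in $N$, and we may take the $f_i$ to be nonnegative Schwartz functions.

**Low frequencies.** Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Write
$$f_i=P_{kd_i}f_i+\sum_{s_i\ge0}\Delta_{kd_i+s_i}f_i,$$
where $P_j$ is the smooth low-frequency projection. Each of the two parts is $O(\mathcal Mf_i)$. Also, for $0\le t\le1$,
$$|P_{kd_i}f_i(x-\gamma_i(2^{-k}t))|\lesssim\mathcal Mf_i(x).$$
So every term in the expansion of $\mathcal B_k$ that contains $P_{kd_i}f_i$ is
$$\lesssim\mathcal Mf_i\cdot M_{\gamma^{(i)}}\big((\mathcal Mf_j)_{j\ne i}\big),$$
where $\gamma^{(i)}$ omits the $i$-th component. Deleting the $i$-th coordinate maps the interior of $\mathcal P_\gamma$ into that of $\mathcal P_{\gamma^{(i)}}$. These terms are therefore bounded by induction and Hölder's inequality.

**High frequencies.** Fix $s=(s_1,\dots,s_n)$, and put
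$$T_k(f_1,\dots,f_n)=\mathcal B_k(\Delta_{kd_1+s_1}f_1,\dots,\Delta_{kd_n+s_n}f_n).$$
Interpolating Theorem A with Proposition 7 at a nearby exponent gives, for some $c>0$,
$$\|T_k(f_1,\dots,f_n)\|_p\lesssim2^{-c|s|}\prod_i\|f_i\|_{p_i}.\tag{14}$$
For sequences $F_i=(F_{i,k})_{|k|\le N}$ put $T^*F=\max_k|T_k(F_{1,k},\dots,F_{n,k})|$. Then
$$\|T^*F\|_p\lesssim C_N\prod_i\|F_i\|_{L^{p_i}(\ell^\infty)},\qquad\|T^*F\|_p\lesssim2^{-c|s|}\prod_i\|F_i\|_{L^{p_i}(\ell^{p_i})}.$$
The first bound follows from $|\Delta_jF_{i,k}|\lesssim\mathcal M(\max_k|F_{i,k}|)$. The second follows by summing the $p$-th powers of (14) and using Hölder's inequality. Interpolation gives
$$\|T^*F\|_p\lesssim C_N^{1/2}\,2^{-c|s|/2}\prod_i\|F_i\|_{L^{p_i}(\ell^{2p_i})}.\tag{15}$$

This interpolation is valid also for $p<1$. Indeed, let $S_i(x)=\|F_i(x)\|_{\ell^{2p_i}}$ and
$$F_{i,k}^z=F_{i,k}\,(|F_{i,k}|/S_i)^{2z-1},$$
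taken to be $0$ where $F_{i,k}=0$. Its $\ell^\infty$ norm on $\operatorname{Re}z=0$, and its $\ell^{p_i}$ norm on $\operatorname{Re}z=1$, are at most $S_i$. For almost every $x$, the function $\log T^*F^z(x)$ is subharmonic and bounded above in the strip. Bound its value at $z=\frac12$ by its Poisson integral. Jensen's inequality on each boundary line, followed by Cauchy–Schwarz in $x$, gives (15).

Apply (15) with $F_{i,k}=\widetilde\Delta_{kd_i+s_i}f_i$, where $\widetilde\Delta_j$ is a wider projection with $\Delta_j\widetilde\Delta_j=\Delta_j$. Since $2p_i\ge2$, the Littlewood–Paley inequality bounds the $i$-th norm by $O(\|f_i\|_{p_i})$. Summing over $s$ and adding the low-frequency terms gives
$$C_N\lesssim1+C_N^{1/2}.$$
Hence $C_N\lesssim1$, which proves the first assertion.

**The range (2).** Suppose all triples are good. Functions with $p_i=\infty$ can be removed, and (2) is an open condition. So it suffices to show that (2) implies $\theta\in\mathcal P_\gamma$.

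This is clear if $1/p\le2$. If $1/p=2+\eta$ with $\eta>0$, then $\eta<1/10$ and $\max_i\theta_i<1-3\eta$. So $\theta$ is majorized by
$$(1-3\eta,\,1-3\eta,\,7\eta,\,0,\dots,0)=10\eta\cdot\tfrac7{10}(e_1+e_2+e_3)+(1-10\eta)(e_1+e_2).$$
It is therefore a convex combination of permutations of this vector, all of which lie in $\mathcal P_\gamma$. ∎

## 7. Necessary conditions

**Proof of Corollary 2.** If some triple is good, apply Theorem 1 to it with three equal exponents, and put the other functions in $L^\infty$. This gives every $p>10/21$.

Suppose no triple is good. The equation $\gamma_1'=\gamma_2'$ has at most one positive root, so all the $\gamma_i'$ coincide at one point $t_0>0$.

When such a $t_0$ exists, $p\ge1/2$ is necessary, as shown in [GLZ]. Indeed, let $f_i$ be the indicator of an interval of length $C\delta^2$ centred at $-\gamma_i(t_0)$. For large $C$, Taylor's formula gives $M_\gamma(f_1,\dots,f_n)\gtrsim\delta^2$ on $[-\delta,\delta]$. So (1) forces $\delta^{2+1/p}\lesssim\delta^{2/p}$, that is, $p\ge1/2$. ∎

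**Proof of Proposition 3.** The example uses arithmetic progressions, in the spirit of Christ's examples for linear averages [Ch]. Relabel so that $(i,j,l)=(1,2,3)$. For $j=2,3$ put
$$u_j=\gamma_1-\gamma_j,\qquad q_j=\frac1{u_j'}-\frac1{\gamma_1'},\qquad\text{and let}\quad\varrho=\frac{q_2}{q_3-q_2}.$$
The ratio
$$\frac{q_3}{q_2}=\frac{\gamma_3'(\gamma_1'-\gamma_2')}{\gamma_2'(\gamma_1'-\gamma_3')}$$
is not constant, because $\gamma_1'\gamma_2'$, $\gamma_1'\gamma_3'$ and $\gamma_2'\gamma_3'$ have distinct degrees. Choose a compact interval $I\subset(0,\infty)$ near which $\gamma_1',\gamma_2',\gamma_3'$ are distinct and $\varrho'\ne0$. There let $\Psi'=1/(q_3-q_2)$ and $\Phi_j=\Psi\circ u_j^{-1}$.

Write $x=\gamma_1(s)$ with $s\in I$, and $a=x-\gamma_1(t)$. For small $a$, Taylor's formula gives $u_j^{-1}(x-\gamma_j(t))=s+aq_j(s)+O(a^2)$. Hence
$$\begin{aligned}\Phi_2(x-\gamma_2(t))&=\Psi(s)+a\varrho(s)+O(a^2),\\ \Phi_3(x-\gamma_3(t))&=\Psi(s)+a\varrho(s)+a+O(a^2).\end{aligned}\tag{16}$$

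For large $N$ let
$$E_1=\bigcup_{m=1}^N[mN^{-3},\,mN^{-3}+N^{-4}].$$
For $j=2,3$ let $E_j$ be the set of $y$ near $u_j(I)$ with $\operatorname{dist}(\Phi_j(y),N^{-3}\mathbb Z)\le CN^{-4}$. Then $|E_1|=N^{-3}$ and $|E_2|,|E_3|\lesssim N^{-1}$. Take $f_j=1_{E_j}$ for $j\le3$, and let the other functions be the indicator of a fixed large interval.

Put
$$S_m=\{s\in I:\ \operatorname{dist}(N^3\Psi(s)+m\varrho(s),\mathbb Z)\le1/N\}.$$
If $C$ is large, (16) shows that $M_\gamma(f_1,\dots,f_n)(\gamma_1(s))\gtrsim N^{-4}$ for $s\in\bigcup_{m=1}^NS_m$.

The phase defining $S_m$ has derivative of size $\sim N^3$. So $|S_m|\sim1/N$, and $S_m$ has density $O(1/N)$ in every interval of length at least $N^{-3}$.

For $m\ne m'$, points of $S_m\cap S_{m'}$ satisfy $\operatorname{dist}((m-m')\varrho(s),\mathbb Z)\le2/N$. They are therefore covered by $O(|m-m'|)$ intervals of length $(N|m-m'|)^{-1}\ge N^{-2}$. Thus $|S_m\cap S_{m'}|\lesssim N^{-2}$, and Cauchy–Schwarz gives $|\bigcup_mS_m|\gtrsim1$.

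So (1) implies $N^{-4}\lesssim N^{-3/p_1-1/p_2-1/p_3}$. Let $N\to\infty$. ∎

## References

[BK] L. Becker, B. Krause, *On multi-linear maximal operators along homogeneous curves*, arXiv:2508.09080.

[Ch] M. Christ, *On certain elementary trilinear operators*, Math. Res. Lett. 8 (2001).

[DO] C. Demeter, W. O'Regan, *Incidence estimates for quasi-product sets and applications*, arXiv:2511.15899.

[ES] G. Elekes, E. Szabó, *How to find groups? (and how to use them in Erdős geometry?)*, Combinatorica 32 (2012).

[G] L. Grafakos, *Modern Fourier Analysis*, 3rd ed., Springer, 2014.

[GLZ] J. Guo, X. Li, G. Zhan, *Boundedness of multilinear Hilbert transforms along moment curves*, arXiv:2609.07513.

[HL] B. Hu, V. Lie, *On the boundedness of the curved trilinear Hilbert transform and the curved $n$-linear maximal operator in the quasi-Banach regime*, arXiv:2511.07373.

[KMPWW] D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, *The multilinear circle method and a question of Bergelson*, arXiv:2411.09478.

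[LPPS] J. Li, M.-Q. Pham, T. Pham, C.-Y. Shen, *Explicit dimension expansion for analytic maps and spectral averaging for Jacobi operators with singular site laws*, arXiv:2611.41745.

[NSW] A. Nagel, E. M. Stein, S. Wainger, *Differentiation in lacunary directions*, Proc. Nat. Acad. Sci. USA 75 (1978).

[OWY] W. O'Regan, S. Wu, G. Yi, *Two-ends Furstenberg inequality for transversal families and applications to Fourier decay*, arXiv:2607.08461.

[RZ] O. Raz, J. Zahl, *On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes–Rónyai theorem*, Geom. Funct. Anal. 34 (2024).

[S] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[WW] H. Wang, S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.
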